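\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\FV}{{\mathbf{V}}}\newcommand{\FW}{{\mathbf{W}}}
\newcommand{\BA}{{\mathbb{A}}}
\newcommand{\fo}{{\mathfrak{o}}}\newcommand{\fp}{{\mathfrak{p}}}
\newcommand{\so}{{\mathfrak{so}}}
\newcommand{\CP}{{\mathcal{P}}}\newcommand{\CS}{{\mathcal{S}}}
\newcommand{\CK}{{\mathcal{K}}}\newcommand{\CN}{{\mathcal{N}}}
\newcommand{\CG}{{\mathcal{G}}}\newcommand{\CH}{{\mathcal{H}}}
\newcommand{\CR}{{\mathcal{R}}}
\newcommand{\SO}{{\mathrm{SO}}}\newcommand{\RO}{{\mathrm{O}}}
\newcommand{\GL}{{\mathrm{GL}}}\newcommand{\SL}{{\mathrm{SL}}}
\newcommand{\Orb}{{\mathrm{Orb}}}\newcommand{\Ind}{{\mathrm{Ind}}}
\newcommand{\Nm}{{\mathrm{Nm}}}\newcommand{\Tr}{{\mathrm{Tr}}}
\newcommand{\Ad}{{\mathrm{Ad}}}\newcommand{\Lie}{{\mathrm{Lie}}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\spl}{{\mathrm{sp}}}
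\newcommand{\ii}{{\mathbf{i}}}
\newcommand{\pair}[1]{\langle {#1} \rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Gross--Prasad periods and Galois distinction for orthogonal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We set up a comparison of relative trace formulas of Jacquet--Rallis type for $\SO(n+1)\times\SO(n)$, and prove its fundamental lemma in every rank and every odd residue characteristic. We apply it to tempered cuspidal representations of multiplicity one, under a local condition at one split place. If such a representation and its quadratic twist have nonzero Gross--Prasad periods, then it has a quadratic base change with a nonzero Gross--Prasad period and a nonzero Galois period. The converse also holds. The groups need not be quasi-split and the representations need not be generic.
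\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection*{Overview}
Let $E/F$ be a quadratic extension. Prasad \cite{pra} predicts that the representations of a reductive group over $E$ which are distinguished by an $F$-form, against a certain quadratic character, come by base change from a companion group over $F$. For orthogonal and symplectic groups the known results are mostly local. C. Zhang \cite{zhc} showed that theta lifts of regular supercuspidal representations preserve Galois distinction when $E/F$ is unramified. C. Wang \cite{wan} studied Prasad's conjecture for regular supercuspidal representations, and Beuzart-Plessis and Wan \cite{bpw} computed the total multiplicity of certain discrete $L$-packets. Global Galois periods have been related to base change for general linear and unitary groups, e.g. in \cite{fli,jy,gw}. For orthogonal groups of arbitrary rank this relation is conjectural (cf. \cite[Conjecture 2]{mo}).

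Besides theta lifting, there is a second basic operation connecting classical groups of different sizes, namely restriction from $\SO(n+1)$ to $\SO(n)$. Its global form is the Gross--Prasad period \cite{gp}. We study how this period interacts with Galois distinction, and thereby relate global Galois periods of orthogonal groups to base change.

The model is the trace formula of Jacquet and Rallis \cite{jr}. It pairs the diagonal period of $\GL_{n+1}\times\GL_n$ over $E$ with the Galois period, and compares the result with the diagonal period of unitary groups. Its fundamental lemma is due to Yun and Gordon \cite{yun} and to Beuzart-Plessis \cite{bp}, and the first global applications in all ranks are due to W. Zhang \cite{zhw}. In Prasad's terms the unitary group is the companion of the general linear group, which suggests trying the same pairing for orthogonal groups. In low rank, comparisons of a similar shape appear in \cite{jac,fs}. Mao and Wan \cite{mw} recently proved the fundamental lemma for a relative trace formula directed at the orthogonal Gan--Gross--Prasad conjecture. To our knowledge, the comparison with the Galois period of orthogonal groups has not been considered before in general rank.

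\subsection*{Main results}
Let $W\subset V$ be quadratic spaces over $F$ of dimensions $n$ and $n+1$. Put $G=\SO(V)\times\SO(W)$, and embed $H=\SO(W)$ diagonally. Let $\eta$ be the quadratic character of $E/F$, viewed also as a character of special orthogonal groups through the spinor norm. For $F$-forms $V'$ of $V_E$ and $W'$ of $W_E$, put $G'=\SO(V')\times\SO(W')$. Let $\omega$ be Prasad's character of $G'$, which is $\eta$ on the odd-dimensional factor and trivial on the other. We compare
$$H(F)\backslash G(F)/(H(F),\eta)\qquad\text{with}\qquad H(E)\backslash G(E)/(G'(F),\omega).$$

In Section \ref{sec. prelim} we match the regular orbits of the two sides and construct a transfer factor from the Clifford algebra. Our first result (Theorem \ref{thm. FL}) is the fundamental lemma: for an unramified extension of $p$-adic fields with $p$ odd, the units of the two spherical Hecke algebras have matching orbital integrals. It amounts to an identity between two signed counts of self-dual lattices (Theorem \ref{thm. count}). The proof follows the inductive scheme of \cite{bp}. The input in rank one is that a certain representation of $\GL_2$ is a theta lift from two different quadratic algebras, a phenomenon familiar from \cite{ll}.

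Now let $E/F$ be any quadratic extension of number fields, and let $n\geq3$. For cusp forms $\varphi$ on $G(\BA)$ and $\Phi$ on $G(\BA_E)$, put
\begin{align*}
\CP(\varphi)&=\int_{[H]}\varphi(h)\,dh, & \CP^\eta(\varphi)&=\int_{[H]}\varphi(h)\eta(h)\,dh,\\
\CP_E(\Phi)&=\int_{H(E)\backslash H(\BA_E)}\Phi(h)\,dh, & \CP'(\Phi)&=\int_{[G']}\Phi(g)\omega(g)\,dg.
\end{align*}
Our second result (Theorem \ref{thm. main}) concerns tempered cuspidal representations of multiplicity one. We assume that, at one place split in $E$, the representation is supercuspidal or the group is compact. Then the following hold.
\begin{itemize}
\item If $\CP$ and $\CP^\eta$ are nonzero on $\pi$, then $\pi$ has a base change $\Pi$ on which $\CP_E$ and $\CP'$ are nonzero, for a suitable $G'$.
\item If $\CP_E$ and $\CP'$ are nonzero on $\Pi$, then $\Pi$ is a base change of a representation $\pi$, of a suitable $F$-form $G$, on which $\CP$ and $\CP^\eta$ are nonzero.
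\end{itemize}
This is the counterpart for periods of the factorization $L(\frac12,\Pi)=L(\frac12,\pi)L(\frac12,\pi\otimes\eta)$ of the tensor product $L$-function. It gives both directions of Prasad's global prediction for representations with the stated Gross--Prasad periods. Moreover $\Pi_w\cong\pi_v$ at every split place, so the theorem reaches non-generic members of packets. It rests on an exact identity of relative characters (Proposition \ref{prop. comparison}).

We obtain no information on Galois periods when the Gross--Prasad period vanishes. We prove smooth transfer only at split places and for regular support, which is all that we need.

\subsection*{Organization of the paper}
Section \ref{sec. prelim} treats orbits, transfer factors and the elementary cases of transfer. Section \ref{sec. FL} contains the fundamental lemma, and Section \ref{sec. distinction} the global results.

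\subsection*{Assumptions}
All fields have characteristic zero. The residue characteristic is odd in Section \ref{sec. FL}. The global theorem allows arbitrary ramification and arbitrary behaviour at infinity. It uses the endoscopic classification \cite{art,ish,cz}, whose remaining inputs are supplied by the preprints \cite{agikms,hd}, and it does so only through Lemma \ref{lem. rigidity}. The fundamental lemma and Proposition \ref{prop. comparison} are independent of the classification.

\subsection*{Notation and convention}
We write $E=F[\sqrt\delta]$ for a quadratic \'etale algebra and $a\mapsto\bar a$ for its involution. We put $N=n+1$ and $m=\lfloor N/2\rfloor$. Quadratic spaces are non-degenerate, with bilinear form $(\cdot,\cdot)$ and $q(u)=(u,u)$. The spinor norm $\nu$ takes the value $q(u)$ on the reflection in $u$.

For a $p$-adic field $F$ we denote by $\fo$, $\fp$ and $\val$ the ring of integers, its maximal ideal and the normalized valuation. We put $\ii=\sqrt{-1}\in\mathbb C$. For a number field $F$ we write $[G]=G(F)\backslash G(\BA)$, and a place is called split if it splits in $E$. Cuspidal representations are irreducible and unitary. At archimedean places we use smooth vectors and continuous linear forms.

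\section{Preliminaries}\label{sec. prelim}

\subsection{Cyclic vectors}
Let $V$ be a quadratic space of dimension $N$. Let $g\in\SO(V)$, and let $u$ be a \emph{cyclic vector}, that is, $u,gu,\dots,g^{N-1}u$ is a basis. The formula $s(a(g)u)=a(g^{-1})u$, for polynomials $a$, defines an involution $s\in\RO(V)$ with $su=u$ and $sgs=g^{-1}$. Put $y=g+g^{-1}$ and
$$(t,u^\flat)=\begin{cases}(-s,\ u)&\text{if $N$ is even},\\ (gs,\ (g-1)u)&\text{if $N$ is odd}.\end{cases}$$

\begin{lem}\label{lem. eigenspace}
The vectors $y^iu^\flat$, $0\leq i<m$, form a basis of the $(-1)$-eigenspace of the involution $t$. In particular $\det s=(-1)^m$, and
\begin{equation}\label{eq. d}
d(g,u):=\det\left((y^iu^\flat,y^ju^\flat)\right)_{0\leq i,j<m}\neq0.
\end{equation}
\end{lem}

\begin{proof}
The eigenspace is $(1-t)V$. It is spanned by the $(g^i+g^{-i})u$ if $N$ is even, and by the $(g^i-g^{1-i})u$ if $N$ is odd. Hence it is $F[y]u^\flat$. The characteristic polynomial of $g$ is $T^mQ(T+T^{-1})$ or $(T-1)T^mQ(T+T^{-1})$ with $Q$ monic of degree $m$, so $Q(y)u^\flat=0$. The listed vectors are independent, since they involve at most $N$ consecutive powers of $g$.
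\end{proof}

\subsection{Regular orbits}
Let $\FV$ be a quadratic space of rank $N$ over $E$. A \emph{conjugation} is a semilinear involution $\sigma$ with $(\sigma u,\sigma u')=\overline{(u,u')}$. Conjugations correspond to $F$-forms $\FV^\sigma$ of $\FV$.

A \emph{datum} consists of $\FV$, a vector $e$ with $q(e)\in F^\times$, and conjugations $\sigma,\sigma_1,\sigma_2$ such that
\begin{equation}\label{eq. datum}
\sigma e=\sigma_1e=e,\qquad\det(\sigma\sigma_1)=\det(\sigma\sigma_2)=(-1)^m.
\end{equation}
Put $\FW=e^\perp$ and
$$V=\FV^\sigma,\quad W=\FW^\sigma,\quad V'=\FV^{\sigma_2},\quad W'=\FW^{\sigma_1}.$$
The discriminants of $V'$ and $W'$ are $\delta^m$ times those of $V$ and $W$. The space $W'$ need not lie in $V'$. We define $G$, $H$ and $G'$ as in the introduction.

The map $(a,b)\mapsto b^{-1}a$ identifies $H\backslash G/H$ with the set of $H$-conjugacy classes in $\SO(V)$. It also identifies $H(E)\backslash G(E)/G'(F)$ with the set of orbits in $\SO(\FV)$ for the action $(h_2,h_1)\cdot\gamma=h_1\gamma h_2^{-1}$ of $G'(F)$. Put
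$$x(\gamma)=\gamma\sigma_2\gamma^{-1}\sigma_1\in\SO(\FV).$$
We call $g\in\SO(V)$ \emph{regular} if $e$ is cyclic for $g$, and we then write $s_g$ for the involution $s$. We call $\gamma$ \emph{regular} if $e$ is cyclic for $x(\gamma)$. Since $\sigma_1$ fixes $e$ and inverts $x(\gamma)$, in that case
$$\sigma_\gamma:=s_{x(\gamma)}\sigma_1$$
is a conjugation which fixes $e$ and commutes with $x(\gamma)$. An element $(a,b)$ of $G(F)$ or $G(E)$ is regular if $b^{-1}a$ is.

Suppose that $E=F\times F$, so that $\FV=V\times V$. Then $\sigma_i(u,u')=(r_i^{-1}u',r_iu)$ with $r_1\in\RO(W)$ and $r_2\in\RO(V)$ of determinant $(-1)^m$. For $\gamma=(\gamma_1,\gamma_2)$ the first component of $x(\gamma)$ is
\begin{equation}\label{eq. split}
x_1(\gamma)=\gamma_1r_2^{-1}\gamma_2^{-1}r_1.
\end{equation}
The map $x_1$ identifies the $G'$-orbits with the $H$-conjugacy classes in $\SO(V)$.

The numbers $(g^ie,e)$, $0\leq i\leq N$, decide whether $g$ is regular. If it is, they determine it up to conjugation by a unique element of $\RO(W)$. Hence regular orbits are closed and have trivial stabilizers, and at most two rational orbits have given invariants. By \eqref{eq. split} over an algebraic closure, the same is true for $\gamma$, with the invariants $(x(\gamma)^ie,e)\in F$. Both regular loci are Zariski open and nonempty.

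Let $Z$ be the $F$-variety of triples
$$z=(g,k,\gamma)\in\SO(V)\times\SO(\FW)\times\SO(\FV),\qquad g\text{ regular},\quad x(\gamma)=kgk^{-1}.$$
We say that $g$ and $\gamma$ \emph{match} if they come from a point of $Z(F)$. The groups $H$ and $G'$ act on $Z$ by
$$h\cdot z=(hgh^{-1},kh^{-1},\gamma),\qquad(h_2,h_1)\cdot z=(g,h_1k,h_1\gamma h_2^{-1}).$$

\begin{lem}\label{lem. orbits}
The maps $z\mapsto g$ and $z\mapsto\gamma$ are torsors over the two regular loci, under $G'$ and $H$ respectively. Thus matching is a bijection between the rational orbits in their images. Moreover:
\begin{enumerate}
\item a regular $g$ has a match if and only if $\FV^{s_g\sigma}\cong\FV^{\sigma_1}$ and $\FV^{gs_g\sigma}\cong\FV^{\sigma_2}$;
\item a regular $\gamma$ has a match if and only if $\FV^{\sigma_\gamma}\cong V$.
\end{enumerate}
\end{lem}

\begin{proof}
There is only one semilinear map that fixes $e$ and inverts $g$. So the equation $x(\gamma)=kgk^{-1}$ is equivalent to
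\begin{equation}\label{eq. conj}
\sigma_1=k(s_g\sigma)k^{-1},\qquad\sigma_2=(\gamma^{-1}k)(gs_g\sigma)(\gamma^{-1}k)^{-1}.
\end{equation}
The fibre over $g$ therefore consists of the pairs of isometries $\FW^{s_g\sigma}\to W'$ and $\FV^{gs_g\sigma}\to V'$ whose $E$-linear extensions have determinant one. By \eqref{eq. datum} and Lemma \ref{lem. eigenspace}, the two conjugations in each equation of \eqref{eq. conj} agree on the determinant line. So every isometry has determinant $\pm1$, and we can adjust the sign by a reflection. Together with Witt's theorem this proves the assertions about $g$. Similarly, the fibre over $\gamma$ consists of the $k\in\SO(\FW)$ with $k\sigma k^{-1}=\sigma_\gamma$, and the same argument applies.
\end{proof}

\subsection{Transfer factors}
Assume that $E$ is a field. Let $\Gamma$ be the group generated by the anisotropic vectors in the Clifford algebra of $\FV$, in which $u^2=q(u)$. It surjects onto $\RO(\FV)$ with kernel $E^\times$, and $\nu(u_1\cdots u_r)=\prod q(u_i)$ defines a character $\nu:\Gamma\to E^\times$. We write $a\mapsto\bar a$ for the automorphism induced by $\sigma$. Put $\kappa=(-1)^{m(m-1)/2}$.

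For regular $g$, let $t$ be attached to $(g,e)$. Let $c_g\in\Gamma$ be the product of an orthogonal basis of the $(-1)$-eigenspace of $t$, chosen to have the same exterior product as the basis in Lemma \ref{lem. eigenspace}. Then $c_g$ lifts $t$, depends continuously on $g$ over a local field, and satisfies
$$\bar c_g=c_g,\qquad\nu(c_g)=d(g,e),\qquad c_g^2=\kappa\, d(g,e).$$
For $z=(g,k,\gamma)\in Z(F)$ put
$$(\sigma_*,j)=\begin{cases}(-\sigma_1,\ k)&\text{if $N$ is even},\\ (\sigma_2,\ \gamma^{-1}k)&\text{if $N$ is odd}.\end{cases}$$
By \eqref{eq. conj} we have $\sigma_*=j(t\sigma)j^{-1}$.

Choose a lift $c\in\Gamma$ of $\sigma_*\sigma$, independent of $z$. Then $c\bar c$ is a scalar, it lies in $F^\times$, and $\Nm_{E/F}\nu(c)=(c\bar c)^2$. By Hilbert's Theorem 90 we can rescale $c$ so that $\nu(c)=\kappa c\bar c$. We fix such a $c$ as part of the datum. If $\tilde j\in\Gamma$ lifts $j$, there is $\lambda\in E^\times$ with
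\begin{equation}\label{eq. lambda}
\tilde j^{-1}\,c\,\bar{\tilde j}=\lambda c_g.
\end{equation}

\begin{lem}\label{lem. factor}
The element $D(z)=\lambda\nu(\tilde j)$ lies in $F^\times$, and its class modulo $\Nm_{E/F}E^\times$ depends only on $z$. The action of $h\in H(F)$ multiplies this class by $\nu(h)$. The action of an element of $G'(F)$ multiplies it by the spinor norm of the component in the odd-dimensional factor. Moreover
\begin{equation}\label{eq. norm}
\lambda\bar\lambda\,d(g,e)=\nu(c).
\end{equation}
\end{lem}

\begin{proof}
Multiplying \eqref{eq. lambda} by its conjugate gives $c\bar c=\lambda\bar\lambda c_g^2$, which is \eqref{eq. norm}. Applying $\nu$ to \eqref{eq. lambda} gives $\overline{\nu(\tilde j)}\nu(c)=\lambda^2d(g,e)\nu(\tilde j)$. Together these show that $D(z)\in F^\times$. Replacing $\tilde j$ by $a\tilde j$ multiplies $D(z)$ by $a\bar a$.

The action of $h$ replaces $\tilde j$ by $\tilde j\tilde h^{-1}$ and $c_g$ by $\tilde hc_g\tilde h^{-1}$, where $\tilde h$ is a lift fixed by $\sigma$. This does not change $\lambda$. The action of $G'(F)$ replaces $j$ by $h_*j$, where $h_*$ is the odd-dimensional component. It has an even lift $\tilde h_*$ fixed by $\sigma_*$, which means that $c\bar{\tilde h}_*c^{-1}=\tilde h_*$. Again $\lambda$ does not change. Finally, $\nu(\tilde h_*)$ is the spinor norm of $h_*$, because scaling a quadratic form does not affect the spinor norm on $\SO$.
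\end{proof}

Over a local field we define the \emph{transfer factor} by $\Delta(z)=\eta(D(z))$, and by $\Delta=1$ if $E$ is split. It is locally constant and satisfies
\begin{equation}\label{eq. equivariance}
\Delta((h,g')\cdot z)=\eta(h)\omega(g')\Delta(z),\qquad(h,g')\in H(F)\times G'(F).
\end{equation}
For a datum over a number field and $z\in Z(F)$, we have $\prod_v\Delta_v(z)=1$.

\subsection{Orbital integrals}
Let $F$ be local. For $f\in C_c^\infty(G(F))$ and $f'\in C_c^\infty(G(E))$ put
$$\tilde f(g)=\int_{H(F)}f(h^{-1}g,h^{-1})\,dh,\qquad\tilde f'(\gamma)=\int_{H(E)}f'(h^{-1}\gamma,h^{-1})\,dh.$$
For regular $g$ and $\gamma$ define
\begin{align*}
\Orb(g,f)&=\int_{H(F)}\tilde f(h^{-1}gh)\eta(h)\,dh,\\
\Orb(\gamma,f')&=\int_{G'(F)}\tilde f'(h_1^{-1}\gamma h_2)\,\omega(h_2,h_1)\,dh_2\,dh_1.
\end{align*}
We say that $f$ and $f'$ \emph{match} if
$$\Orb(g,f)=\Delta(z)\Orb(\gamma,f')\qquad\text{for all }z=(g,k,\gamma)\in Z(F),$$
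and the orbital integrals of both functions vanish at the regular elements that have no match.

\begin{lem}\label{lem. regular transfer}
If $f$ is supported on regular elements that have a match, then it matches a function $f'$ with regular support. The same holds with $f$ and $f'$ interchanged.
\end{lem}

\begin{proof}
By Lemma \ref{lem. orbits}, $Z(F)$ is a principal bundle over each of its two open images. Choose $\phi\in C_c^\infty(Z(F))$ with $\tilde f(g)=\int_{G'(F)}\phi(g'\cdot z)\,dg'$. Put
$$\phi'(\gamma)=\int_{H(F)}(\phi\Delta)(h\cdot z)\,dh,\qquad f'(a,b)=\phi'(b^{-1}a)\beta(b),$$
where $\beta\in C_c^\infty(H(E))$ has integral one. Then $\tilde f'=\phi'$, and the matching follows from \eqref{eq. equivariance}. The other direction is symmetric.
\end{proof}

Now suppose that $E=F\times F$. Put $r=(r_2,r_1)$ and $r_0=(r_1,r_1)$ in $\RO(V)\times\RO(W)$. Then $G'(F)=\{(g,rgr^{-1})\}\subset G(F)\times G(F)$. We take the measures on $G'(F)$ and $H(E)$ from those on $G(F)$ and $H(F)$, and put $f^\sharp(g)=f(r_0g^{-1}r^{-1})$.

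\begin{lem}\label{lem. split}
Suppose that $E$ is split.
\begin{enumerate}
\item The function $f_1*f_2^\sharp$ matches $f_1\otimes f_2$.
\item If an irreducible representation $\rho_1\boxtimes\rho_2$ of $G(E)$ has a nonzero $G'(F)$-invariant linear form, then $\rho_1\cong\rho_2$.
\end{enumerate}
\end{lem}

\begin{proof}
All regular elements have a match by Lemma \ref{lem. orbits}. Identify $\gamma_i$ with $(\gamma_i,1)\in G(F)$. Then
$$\Orb(\gamma,f_1\otimes f_2)=\int_{H(F)^2}\int_{G(F)}f_1(h^{-1}\gamma_1g)\,f_2(h'^{-1}\gamma_2rgr^{-1})\,dg\,dh\,dh'.$$
After the substitution $g\mapsto r^{-1}\gamma_2^{-1}h'r_0g$, this becomes $\Orb(x_1(\gamma),f_1*f_2^\sharp)$ by \eqref{eq. split}. This proves (1).

In (2) we have $\rho_2\circ\Ad(r)\cong\rho_1^\vee$. The even-dimensional one of $V$ and $W$ has dimension $2m$. By Lemma \ref{lem. eigenspace}, a generic element of its special orthogonal group is conjugated to its inverse by an element of determinant $(-1)^m$. In odd dimension the corresponding conjugation is inner. Comparing characters, we get $\rho_1^\vee\cong\rho_1\circ\Ad(r)$, and (2) follows.
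\end{proof}

\section{The fundamental lemma}\label{sec. FL}
In this section $F$ is a $p$-adic field with $p$ odd, $E/F$ is the unramified quadratic extension, and $\delta\in\fo^\times$. We first state an identity of lattice counts. We prove it for Lie algebras, then for groups, and finally translate it into orbital integrals.

\subsection{Lattice counts}
Let $V$ be a quadratic space over $F$ of any dimension $N\geq0$. Let $\sigma$ be the natural conjugation of $\FV=V\otimes E$. By a \emph{lattice} we mean a self-dual $\fo_E$-lattice in $\FV$. The lattices stable under a conjugation correspond to the self-dual $\fo$-lattices in its fixed space.

We use the following standard facts over $F$ and over $E$ \cite[\S92]{om}. The special orthogonal group is transitive on self-dual lattices. The stabilizer of one of them in the orthogonal group has spinor norms of even valuation. A space containing a self-dual lattice is determined by its dimension and discriminant. In particular there is a function $\epsilon$ from lattices to $\{\pm1\}$, unique up to sign, such that
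$$\epsilon(h\Lambda)=(-1)^{\val\nu(h)}\epsilon(\Lambda),\qquad h\in\RO(\FV).$$

Let $X$ be an element $g\in\SO(V)$ or an element $A\in\so(V)$, and let $u\in V$ be cyclic for $X$. In the first case $s$ and $d(g,u)$ have been defined. In the second case put $s(a(A)u)=a(-A)u$. Define $d(A,u)$ by \eqref{eq. d} with $y=A^2$, taking $u^\flat=u$ if $N$ is even and $u^\flat=Au$ if $N$ is odd. It is nonzero, because the $y^iu^\flat$ form a basis of an eigenspace of $s$. Put
$$C(X,u)=\sum_{\sigma\Lambda=\Lambda}\epsilon(\Lambda),\qquad C'(X,u)=\sum_{s\sigma\Lambda=\Lambda}\epsilon(\Lambda),$$
where both sums run over lattices with $u\in\Lambda$ and $X\Lambda\subset\Lambda$. Such lattices lie between $\sum_{i<N}\fo_EX^iu$ and its dual. So the sums are finite, and they are locally constant in $(X,u)$.

\begin{thm}\label{thm. count}
We have $C(X,u)=\ii^{\val d(X,u)}C'(X,u)$. In particular both sums vanish if $\val d(X,u)$ is odd.
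\end{thm}

\begin{rem}
Let $V$ be a hyperbolic plane, and suppose that $A$ has integral eigenvalues and $q(u)\in\fo$. The lattices in $C(A,u)$ form a chain of $\val q(u)+1$ terms with alternating signs. The space $\FV^{s\sigma}$ is anisotropic, and it has one self-dual lattice or none according as $\val q(u)$ is even or odd. In the even case this lattice is the middle term of the chain.
\end{rem}

\subsection{Theta lifts in rank one}\label{subsec. rank one}
Let $L_0$ be a finite \'etale $F$-algebra, and let $L=L_0[A]$ be a quadratic \'etale $L_0$-algebra with $A^2\in L_0^\times$. Put $L_E=L\otimes E$ and $L'=L_0[\sqrt\delta A]\subset L_E$. Let $x\mapsto x^*$ be the involution of $L_E$ that is trivial on $L_0\otimes E$ and sends $A$ to $-A$. Put $\Nm\,x=xx^*$ and $\Tr\,x=x+x^*$. The involution $\sigma$ of $L_E$ has fixed algebra $L$, and $\sigma'=\sigma\circ*$ has fixed algebra $L'$.

Let $L^1$, $L'^1$ and $L_E^1$ be the kernels of $\Nm$. For $h=x/x^*\in L_E^1$ put
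$$\epsilon(h)=(-1)^{\val\Nm_{L_E/E}(x)}.$$
The spinor norm of $h$ on a hermitian $L_E$-module of rank one is $\Nm_{L_E/E}(x)$. This follows from Zassenhaus's formula $\nu(h)=\det(\frac{1+h}2)$ and continuity.

\begin{lem}\label{lem. characters}
There are unitary characters $\theta$ of $L^\times$ and $\theta'$ of $L'^\times$ with the following properties.
\begin{enumerate}
\item $\theta=\epsilon$ on $L^1$, and $\theta'=\epsilon$ on $L'^1$.
\item Over each field factor of $L_0$, the two-dimensional representations $\Ind\,\theta$ and $\Ind\,\theta'$ of the Weil group are isomorphic.
\item If $x\in L^\times$ and $x'\in L'^\times$ satisfy $\Nm\,x=\Nm\,x'$, then $\val\Nm_{L/F}(x)$ is even and
$$\theta(x)=\theta'(x')\,\epsilon(x'/x)\,\ii^{\val\Nm_{L/F}(x)}.$$
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $L_0$ is a field. Put $\eta_0=\eta\circ\Nm_{L_0/F}$. Condition (1) says that $\theta/\theta^*=\eta_0\circ\Nm$, and likewise for $\theta'$.

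If $\delta$ is a square in $L_0$, then $\eta_0=1$ and $L\cong L'$, and we take $\theta=\theta'=1$. Suppose that $\delta$ is not a square in $L_0$. If $L$ is split, then $L'\cong L_0(\sqrt\delta)$, and we take $\theta=(\eta_0,1)$ and $\theta'=1$. If $L'$ is split we make the symmetric choice.

In the remaining case $L_E$ is a biquadratic field over $L_0$. The character $\eta_0\circ\Nm$ of $L^\times$ is nontrivial, and trivial on $L_0^\times$. So it equals $\theta/\theta^*$ for a unitary character $\theta$. The irreducible representation $\Ind\,\theta$ is invariant under twisting by $\eta_0$ and by the quadratic character of $L$. Hence it is invariant under twisting by the quadratic character of $L'$, and so equals $\Ind\,\theta'$ for some $\theta'$. Its invariance under $\eta_0$ gives $\theta'/\theta'^*=\eta_0\circ\Nm$. This proves (1) and (2).

In all cases we have
\begin{equation}\label{eq. theta relations}
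\theta(z\sigma(z))=\theta'(z\sigma'(z))\quad(z\in L_E^\times),\qquad\theta(a)=\theta'(a)\eta_0(a)\quad(a\in L_0^\times).
\end{equation}
In the biquadratic case this follows by restricting the representation in (2) to $L_E$, and by taking its determinant.

For (3), by continuity we may assume that $\Tr\,x+\Tr\,x'$ is invertible. Let $a$ be its inverse, and let $z=x+x'$. The relation $\Nm\,x=\Nm\,x'$ gives
$$x=a\,z\sigma(z),\qquad x'=a\,z\sigma'(z).$$
Put $l=\val\Nm_{L_E/E}(z)$. Then $x'/x=\sigma(z)^*/\sigma(z)$, so $\epsilon(x'/x)=(-1)^l$. Also $\val\Nm_{L/F}(x)=2\val\Nm_{L_0/F}(a)+2l$. Therefore
$$\epsilon(x'/x)\,\ii^{\val\Nm_{L/F}(x)}=\eta_0(a),$$
and this equals $\theta(x)/\theta'(x')$ by \eqref{eq. theta relations}.
\end{proof}

Fix an additive character $\psi$ of $F$ of conductor $\fo$, and fix $b\in L_0^\times$. The group $\SL_2(L_0)$ acts on the Schwartz spaces $\CS(L)$ and $\CS(L')$ by the Weil representations attached to $\Nm$ and $\psi_b=\psi(\Tr_{L_0/F}(b\,\cdot))$. Their restrictions to $\SL_2(F)$ are the Weil representations attached to $\psi$ and the quadratic form $\Tr_{L_0/F}(b\,\Nm\,x)$.

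Let $\CK$ be the Kirillov model, with respect to $\psi_b$, of the representation of $\GL_2(L_0)$ with parameter $\Ind\,\theta\cong\Ind\,\theta'$. It consists of locally constant functions on $L_0^\times$. For $\phi\in\CS(L)$ put
\begin{equation}\label{eq. T}
(T\phi)(\Nm\,x)=|\Nm_{L/F}(x)|^{1/2}\,\theta(x)\int_{L^1}\phi(hx)\theta(h)\,dh,\qquad x\in L^\times,
\end{equation}
and extend $T\phi$ by zero to $L_0^\times$. Define $T'$ on $\CS(L')$ in the same way, using $\theta'$. Put $\CN=\Nm(L^\times)\cap\Nm(L'^\times)$.

\begin{lem}\label{lem. kirillov}
The maps $T$ and $T'$ take values in $\CK$ and are $\SL_2(L_0)$-equivariant. Multiplication by ${\bf1}_\CN$ is an $\SL_2(L_0)$-equivariant operator on $\CK$.
\end{lem}

\begin{proof}
We may again assume that $L_0$ is a field. The first assertion is the construction of the representation with parameter $\Ind\,\theta$ by theta lifting. See \cite[\S1 and Theorems 4.6, 4.7]{jl} when $L$ is a field, and \cite[Proposition 1.6 and \S3]{jl} when $L$ is split. This representation is isomorphic to its twist by the quadratic character of $L$. In the Kirillov model the isomorphism is multiplication by that character, which therefore commutes with $\SL_2(L_0)$. The same holds for $L'$, and ${\bf1}_\CN$ is a polynomial in the two characters.
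\end{proof}

\subsection{Lie algebras}
We prove Theorem \ref{thm. count} for $X=A$ by induction on $N$. For $N\leq1$ we have $s=1$ and $d=1$, and there is nothing to prove. Let $N\geq2$.

\begin{lem}\label{lem. induction}
The identity holds if $q(u)\notin\fp$.
\end{lem}

\begin{proof}
If $q(u)\notin\fo$, both sums are empty. Suppose that $q(u)$ is a unit. Put $V_1=u^\perp$ and $u_1=Au\in V_1$, and define $A_1\in\so(V_1)$ by
$$A\xi=A_1\xi-q(u)^{-1}(\xi,u_1)u,\qquad\xi\in V_1.$$
By induction on $l$, the vector $A_1^lu_1-A^{l+1}u$ is a combination of the $A^ju$ with $j<l+1$ and $j\equiv l+1\bmod2$. It follows that $u_1$ is cyclic for $A_1$, with involution $-s|_{V_1}$. It also follows that $d(A,u)$ equals $d(A_1,u_1)$ if $N$ is odd, and $q(u)d(A_1,u_1)$ if $N$ is even.

The lattices containing $u$ are the $\fo_Eu\oplus\Lambda_1$, where $\Lambda_1$ is a lattice in $V_1\otimes E$. Such a lattice is $A$-stable if and only if $u_1\in\Lambda_1$ and $A_1\Lambda_1\subset\Lambda_1$. Using the sign function $\Lambda_1\mapsto\epsilon(\fo_Eu\oplus\Lambda_1)$, we get $C(A,u)=C(A_1,u_1)$ and $C'(A,u)=C'(A_1,u_1)$. Now apply the induction hypothesis.
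\end{proof}

\begin{proof}[Proof of Theorem \ref{thm. count} for Lie algebras]
By local constancy we may assume that $A$ has distinct eigenvalues. Put $V_0=\ker A$, which has dimension $N-2m\leq1$. Let $L$ and $L_0$ be the algebras generated by $A$ and $A^2$ on the image of $A$. Write $u=u_L+z_0$ with $u_L\in AV$ and $z_0\in V_0$. In the notation of \S\ref{subsec. rank one},
$$V=Lu_L\oplus V_0,\qquad V^\flat:=\FV^{s\sigma}=L'u_L\oplus V_0.$$
There is $b\in L_0^\times$ such that $q(xu_L)=\Tr_{L_0/F}(b\,\Nm\,x)$ for all $x\in L$ and all $x\in L'$.

The metaplectic cover of $\SL_2(F)$ acts on $\CS(V)$, on $\CS(V^\flat)$ and on $\CK\otimes\CS(V_0)$. By Lemma \ref{lem. kirillov}, the maps $T$ and $T'$ extend to equivariant maps from the first two spaces to the third. On the third space, the upper unipotent element $n(\beta)$ acts by multiplication by $\psi(\beta Q)$, where
$$Q(a,z)=\Tr_{L_0/F}(ba)+q(z),\qquad(a,z)\in L_0^\times\times V_0.$$

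The conjugacy class of $A$ under $\SO(V)$ is closed, and its centralizer is $L^1$. So $L^1$ has finitely many orbits on the lattices stable under $\sigma$ and $A$. Summing over representatives, put
$$\phi=\sum_\Lambda\frac{\epsilon(\Lambda)}{\mathrm{vol}(\mathrm{Stab}_{L^1}\Lambda)}\,{\bf1}_{\Lambda\cap V}\in\CS(V).$$
Define $\phi'\in\CS(V^\flat)$ similarly, using $L'^1$ and the lattices stable under $s\sigma$ and $A$. Empty sums are zero. Since the lattices are self-dual, both functions are fixed by the unique lift of $\SL_2(\fo)$. Hence so is
$$\Phi={\bf1}_\CN\cdot\left(T\phi-\ii^{\val d(A,u)}\,T'\phi'\right)\in\CK\otimes\CS(V_0).$$

We compute $\Phi(a,z)$ for $a=\Nm\,x=\Nm\,x'\in\CN$ and $z$ spanning $V_0$. The vector $\xi=xu_L+z$ is cyclic for $A$ and satisfies $q(\xi)=Q(a,z)$. By Lemma \ref{lem. characters}(1), the integral in \eqref{eq. T} unfolds to the sum over all lattices stable under $\sigma$ and $A$. Thus
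$$T\phi(a,z)=|\Nm_{L/F}(x)|^{1/2}\,\theta(x)\,C(A,\xi).$$

The element $h=x'/x\in L_E^1\subset\SO(\FV)$ commutes with $A$ and carries $\xi$ to $x'u_L+z\in V^\flat$. Let $s_\xi$ be the involution attached to $(A,\xi)$. Then $s_\xi\sigma$ is the only semilinear map that fixes $\xi$ and anticommutes with $A$. So $h$ conjugates $s_\xi\sigma$ to $s\sigma$, and
$$T'\phi'(a,z)=|\Nm_{L/F}(x)|^{1/2}\,\theta'(x')\,\epsilon(h)\,C'(A,\xi).$$
We also have $d(A,\xi)=\Nm_{L/F}(x)\,d(A,u)$. Lemma \ref{lem. characters}(3) now gives
\begin{equation}\label{eq. Phi}
\Phi(a,z)=|\Nm_{L/F}(x)|^{1/2}\,\theta(x)\left(C(A,\xi)-\ii^{\val d(A,\xi)}C'(A,\xi)\right).
\end{equation}

By Lemma \ref{lem. induction} and local constancy, $\Phi$ vanishes wherever $Q\notin\fp$. So $\Phi$ is fixed by $n(\fp^{-1})$. This subgroup and $\SL_2(\fo)$ generate $\SL_2(F)$. Hence $n(\beta)\Phi=\pm\Phi$ for every $\beta\in F$, and so $n(2\beta)\Phi=\Phi$. Therefore $\Phi$ is supported on the nowhere dense set $Q=0$, which forces $\Phi=0$. Taking $x=x'=1$ and $z=z_0$ in \eqref{eq. Phi} completes the induction.
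\end{proof}

\subsection{General case}
No single Cayley transform applies when $g$ has both eigenvalues $1$ and $-1$ modulo $\fp$. We therefore separate them first.

\begin{proof}[Proof of Theorem \ref{thm. count} for groups]
Both sums are empty unless the characteristic polynomial of $g$ is integral, so assume that it is. Write $\fo[g]=R_1\times R_2$, where $1-g$ is a unit of $R_1$ and is topologically nilpotent in $R_2$. Since $(1-g)^2=g(y-2)$, the two idempotents lie in $\fo[y]$. They give an orthogonal decomposition $V=V_1\oplus V_2$, and we write $u=u_1+u_2$. The determinant of $g$ is one on $V_2$, hence also on $V_1$. As $g$ has no eigenvalue $1$ on $V_1$, the dimension of $V_1$ is even.

Put
$$A_1=\frac{1+g}{1-g}\in\so(V_1),\qquad A_2=\frac{1-g}{1+g}\in\so(V_2).$$
On $V_j$ we have $\fo[A_j]=R_j$ and $\fo[A_j^2]=\fo[y]$. The restriction of $s$ to $V_j$ is the involution attached to $(A_j,u_j)$. Every $g$-stable lattice decomposes along $V_1\oplus V_2$, and on decomposed lattices $\epsilon$ is a product of two sign functions. Therefore
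$$C(g,u)=C(A_1,u_1)C(A_2,u_2),\qquad C'(g,u)=C'(A_1,u_1)C'(A_2,u_2).$$

It remains to check that $\val d(g,u)=\val d(A_1,u_1)+\val d(A_2,u_2)$. The number $d(g,u)$ is a Gram determinant of the $\fo$-module $\fo[y]u^\flat$, which splits along $V_1\oplus V_2$. This settles the case of even $N$. If $N$ is odd, then
$$u^\flat=(g-1)u_1-(1+g)A_2u_2.$$
The operators $g-1$ on $V_1$ and $1+g$ on $V_2$ twist the quadratic form by $2-y$ and $2+y$. These are units in the respective factors of $\fo[y]$, so the valuations are unchanged.
\end{proof}

Now take a datum over $F$ with $q(e)\in\fo^\times$. Let $\Lambda_0$ denote a lattice containing $e$ and stable under $\sigma$, and let $K_0$ be its stabilizer in $G(F)$. Let $\Lambda_1$ denote a lattice containing $e$ and stable under $\sigma_1$ and $\sigma_2$, and let $K_1$ be its stabilizer in $G(E)$. We give volume one to $H(F)\cap K_0$, $H(E)\cap K_1$ and $G'(F)\cap K_1$.

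\begin{thm}\label{thm. FL}
We have the following statements.
\begin{enumerate}
\item If $\Lambda_0$ exists and $\Orb(g,{\bf1}_{K_0})\neq0$, then some lattice containing $e$ is stable under $s_g\sigma$ and $gs_g\sigma$. If $\Lambda_1$ exists and $\Orb(\gamma,{\bf1}_{K_1})\neq0$, then some lattice containing $e$ is stable under $\sigma_\gamma$.
\item If both $\Lambda_0$ and $\Lambda_1$ exist, then ${\bf1}_{K_0}$ matches $\pm{\bf1}_{K_1}$. The sign is $+$ when $\Lambda_0=\Lambda_1$ and $\nu(c)$ is a unit.
\end{enumerate}
\end{thm}

\begin{proof}
The group $H(F)$ is transitive on the $\sigma$-stable lattices containing $e$. Hence
$$\Orb(g,{\bf1}_{K_0})=\epsilon(\Lambda_0)\,C(g,e).$$
Similarly, $\Orb(\gamma,{\bf1}_{K_1})$ is a sum over the lattices $\Lambda=h_1\Lambda_1=\gamma h_2\Lambda_1$. These are the lattices that contain $e$ and are stable under $\sigma_1$ and $x(\gamma)$. The weight of $\Lambda$ is $\epsilon(\Lambda_1)\epsilon(\Lambda)$ if $N$ is even, and $\epsilon(\Lambda_1)\epsilon(\gamma^{-1}\Lambda)$ if $N$ is odd. So this orbital integral is $\pm C'(x(\gamma),e)$, formed with respect to the $F$-form $\FV^{\sigma_\gamma}$. Part (1) now follows from Theorem \ref{thm. count}.

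Assume that both lattices exist. Spaces with a self-dual lattice are determined by their discriminant. So (1) and Lemma \ref{lem. orbits} show that the orbital integrals vanish at the elements that have no match.

Let $z=(g,k,\gamma)\in Z(F)$. Replacing $\Lambda$ by $k\Lambda$ in the sum above, we get
$$\Orb(\gamma,{\bf1}_{K_1})=\epsilon(\Lambda_1)(-1)^{\val\nu(\tilde j)}\,C'(g,e).$$
By \eqref{eq. norm} we have $2\val\lambda=\val\nu(c)-\val d(g,e)$, so
$$\Delta(z)=(-1)^{\val\nu(\tilde j)}\,\ii^{\val\nu(c)-\val d(g,e)}.$$
Each of $\sigma$ and $\sigma_*$ stabilizes a lattice and therefore preserves $\epsilon$. Since $c$ lifts $\sigma_*\sigma$, it follows that $\val\nu(c)$ is even. Theorem \ref{thm. count} gives
$$\Delta(z)\Orb(\gamma,{\bf1}_{K_1})=\epsilon(\Lambda_0)\epsilon(\Lambda_1)(-1)^{\val\nu(c)/2}\,\Orb(g,{\bf1}_{K_0}),$$
which proves (2).
\end{proof}

\section{Distinction}\label{sec. distinction}
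Now $E/F$ is a quadratic extension of number fields and $n\geq3$. We compare the two trace formulas, show that test functions with regular support detect tempered representations, and deduce the main theorem. The overall plan is that of \cite[\S2]{zhw}. Neither trace formula is of positive type, and Lemmas \ref{lem. rigidity} and \ref{lem. integrable} serve to rule out cancellation.

\subsection{A comparison}
Fix a datum over $F$. In what follows, statements about $G(\BA)$ alone do not involve $\sigma_1,\sigma_2$, and statements about $G(\BA_E)$ and $G'$ alone do not involve $\sigma$. Global measures are products of local ones. Fix orthogonal decompositions of the cuspidal spectra into irreducible subspaces, and put
$$I_\pi(f)=\sum_\varphi\CP(\pi(f)\varphi)\overline{\CP^\eta(\varphi)},\qquad J_\Pi(f')=\sum_\Phi\CP_E(\Pi(f')\Phi)\overline{\CP'(\Phi)},$$
where the sums run over orthonormal bases of $\pi$ and $\Pi$.

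Let $\BA^\spl$ be the restricted product of the $F_v$ over the split places. Choose a place $w$ of $E$ above each split $v$. This embeds $G(\BA^\spl)$ in $G(\BA_E)$. Let $\pi^\spl$ and $\Pi^\spl$ denote the components of $\pi$ and $\Pi$ on this group. For an irreducible unitary representation $\tau$ of $G(\BA^\spl)$ put
$$I_\tau=\sum_{\pi^\spl\cong\tau}I_\pi,\qquad J_\tau=\sum_{\Pi^\spl\cong\tau}J_\Pi.$$

We call $\Pi$ a \emph{base change} of $\pi$ if $\Pi_w\cong\pi_v$ for every split $v$ and both places $w$ above $v$. If $\CP'$ is nonzero on $\Pi$, this is equivalent to $\Pi^\spl\cong\pi^\spl$, by Lemma \ref{lem. split}(2).

We use factorizable test functions, with $f'_v=f_{1,v}\otimes f_{2,v}$ at split places. We call $f$ (resp. $f'$) \emph{simple} if the following two conditions hold.
\begin{itemize}
\item At some split place $v_0$, either $G(F_{v_0})$ is compact, or $f_{v_0}$ (resp. $f_{1,v_0}$) is a finite sum of supercuspidal matrix coefficients.
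\item At some non-split place, the function has regular support.
\end{itemize}

\begin{prop}\label{prop. comparison}
Let $f$ and $f'$ be simple.
\begin{enumerate}
\item If $I_\tau(f)\neq0$, there is a regular $g\in\SO(V)(F)$ with $\Orb(g,f_v)\neq0$ at every non-split $v$. If $J_\tau(f')\neq0$, there is a regular $\gamma\in\SO(\FV)(E)$ with $\Orb(\gamma,f'_v)\neq0$ at every non-split $v$.
\item Suppose that $f_v$ matches $f'_v$ at every non-split $v$, and that $f_v=f_{1,v}*f_{2,v}^\sharp$ at every split $v$. Then $I_\tau(f)=J_\tau(f')$ for every $\tau$.
\end{enumerate}
\end{prop}

\begin{proof}
The operators $R(f)$ and $R(f')$ have image in the cuspidal spectra. Integrating their kernels gives
\begin{equation}\label{eq. RTF}
\sum_\pi I_\pi(f)=\sum_g\prod_v\Orb(g,f_v),\qquad\sum_\Pi J_\Pi(f')=\sum_\gamma\prod_v\Orb(\gamma,f'_v),
\end{equation}
where $g$ and $\gamma$ run over the regular rational orbits. The geometric sums are finite, because the invariants lie in a set that is discrete and bounded. Each integral converges because the orbit is closed.

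Under the hypothesis of (2), the two geometric sides are equal. Indeed, an element that contributes has a match at every place. By Lemma \ref{lem. orbits} and the Hasse--Minkowski theorem it has a match over $F$. We then apply Lemma \ref{lem. split}(1) and the product formula for $\Delta$.

It remains to separate $\tau$. By the Dixmier--Malliavin theorem \cite{dm} and linearity, we may assume that $f_v=\alpha_v*\beta_v$ at each split place, with $\alpha_{v_0}=f_{v_0}$ in the supercuspidal case. For $y\in G(\BA^\spl)$ let $f^y$ be obtained from $f$ by replacing $f_v$ with $\alpha_v*y_v*\beta_v$, where $y_v$ stands for a Dirac measure. Define $f'^y$ by treating the $f_{1,v}$ in the same way. In case (2) we factor $f_{1,v}$ and use this factorization on both sides. Then $f^y$ and $f'^y$ are simple, and in case (2) they again satisfy its hypothesis.

Factoring the remaining components as well, we can write $f^y$ as a finite sum of functions $a*y*b$, with $a,b\in C_c^\infty(G(\BA))$ independent of $y$. The operator $R(a)$ maps $L^2_{\rm cusp}$ continuously into bounded functions, and $[H]$ has finite volume. So $\CP\circ R(a)$ and $\CP^\eta\circ R(b^*)$ are represented by vectors $u'$ and $u$ of $L^2_{\rm cusp}$. We have
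$$\sum_\pi I_\pi(a*y*b)=\pair{R(y)u,u'},\qquad I_\tau(a*b)=\pair{p_\tau u,u'},$$
where $p_\tau$ is the projection onto the $\tau$-isotypic subspace. The same formulas hold for $J$.

Consider the direct sum of the two cuspidal spectra as a unitary representation of $G(\BA^\spl)$. By the bicommutant theorem, $p_\tau$ is a weak limit of linear combinations of the operators $R(y)$. So if $\sum_\pi I_\pi(f^y)$ vanishes for all $y$, then $I_\tau(f)=0$, and similarly for $J$. Together with \eqref{eq. RTF} this proves (1). The same argument applied to the difference of the two spectral sides proves (2).
\end{proof}

\subsection{Regular support}
We use the following part of the endoscopic classification for $\SO(U)$, where $\dim U\geq3$ (see \cite[Theorem 1.5.2]{art}, \cite{ish} and \cite[\S2]{cz}). Every cuspidal representation $\rho$ has an Arthur parameter $\boxplus_i\,\mu_i\boxtimes S_{d_i}$, where the $\mu_i$ are unitary cuspidal representations of general linear groups. The parameter gives the Satake parameters of $\rho$ at almost all places. If all $d_i=1$, then every $\rho_v$ lies in the finite $L$-packet of the local parameter, and $\rho_v$ is tempered if and only if that parameter is bounded.

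\begin{lem}\label{lem. rigidity}
Let each of $\rho$ and $\rho'$ be a cuspidal representation of $G(\BA)$ or of $G(\BA_E)$. Suppose that $\rho$ is tempered, and that $\rho$ and $\rho'$ have the same components at all places above almost every split place. Then $\rho'$ is tempered, and the two Arthur parameters become equal over $E$. For given $\rho$, only finitely many such $\rho'$, counted with multiplicity, are spherical outside a given finite set.
\end{lem}

\begin{proof}
We treat each factor of $G$ separately, by the argument of \cite{ram}. Temperedness at one unramified place forces all $d_i=1$ in both parameters. Let $M$ and $M'$ be the parameters over $E$, obtained by base change \cite[Chapter III]{ac} when necessary. They are isobaric sums of unitary cuspidal representations, and $M$ is tempered.

Let $\mu$ be a constituent of $M$. The partial Rankin--Selberg $L$-functions of $M\times\mu^\vee$ and $M'\times\mu^\vee$ differ only at places of degree two over $F$. The exponents of $M'$ are bounded by a constant smaller than $1/2$ \cite{lrs}. So the Euler products over those places converge absolutely near $1$, and the two poles at $1$ have the same order. By \cite{js}, $\mu$ has the same multiplicity in $M$ and $M'$. Comparing dimensions gives $M=M'$.

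By \cite[Chapter III]{ac}, only finitely many parameters over $F$ have base change $M$, and they are bounded at every place. So $\rho'$ is tempered, and each of its local components lies in a finite set. The last assertion follows from the finite dimensionality of spaces of cusp forms of fixed level, $K_\infty$-type and infinitesimal character.
\end{proof}

Let $v$ be a non-split place. Let $(\CG,\CH,\CR,\chi)$ be one of
$$(G(F_v),H(F_v),H(F_v),\eta),\qquad(G(E_v),H(E_v),G'(F_v),\omega).$$
Let $\Xi$ be Harish-Chandra's function on $\CG$, and put $\varsigma(g)=1+\log\|g\|$. We need three known facts about an irreducible tempered representation $\rho$ of $\CG$.
\begin{enumerate}
\item[(a)] The space of $\CH$-invariant linear forms on $\rho$ has dimension at most one \cite{wal1,sz}.
\item[(b)] We have $\int_\CH\Xi\,\varsigma^D<\infty$ for every $D$. Every $\CH$-invariant linear form equals $u\mapsto\int_\CH\pair{\rho(h)u,u_0}\,dh$ for a smooth vector $u_0$. See \cite[Lemme 4.9, Proposition 5.7]{wal2}, and \cite[\S\S2--3]{luo} for all local fields of characteristic zero.
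\item[(c)] Smooth matrix coefficients are bounded by a multiple of $\Xi$ \cite{chh}. In the archimedean case the constant is bounded by the product of fixed Sobolev norms of the two vectors \cite{sun}.
\end{enumerate}

The next lemma adapts the appendix to \cite{zhw}, by Ichino and W. Zhang. The estimate for Galois periods in its proof follows the method of \cite{lag,kt}.

\begin{lem}\label{lem. integrable}
Let $\rho$ be irreducible and tempered. Let $\ell$ be an $\CH$-invariant linear form on $\rho$, and let $\ell'$ be an $(\CR,\chi)$-equivariant one. Then the distribution $f\mapsto\sum_\varphi\ell(\rho(f)\varphi)\overline{\ell'(\varphi)}$ is given by a locally integrable function.
\end{lem}

\begin{proof}
Choose $u_0$ as in (b), and put $\Psi(g)=\ell'(\rho(g)u_0)$. The distribution is
$$f\longmapsto\int_\CH\int_\CG f(g)\overline{\Psi(g^{-1}h^{-1})}\,dg\,dh.$$
So it suffices to prove that $\int_\CH\int_\Omega|\Psi(gh)|\,dg\,dh<\infty$ for every compact $\Omega\subset\CG$. We claim that, for some $D\geq0$,
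\begin{equation}\label{eq. bound}
\int_\CR\Xi(r)\varsigma(r)^{-D}dr<\infty,\qquad|\Psi(g)|\ll\varsigma(g)^D\int_\CR\Xi(rg)\varsigma(r)^{-D}dr.
\end{equation}
The doubling formula for $\Xi$ gives $\int_\Omega\Xi(rgh)\,dg\ll\Xi(r)\Xi(h)$. So \eqref{eq. bound} implies $\int_\Omega|\Psi(gh)|\,dg\ll\Xi(h)\varsigma(h)^D$, which is integrable over $\CH$ by (b).

In the first case, $\eta$ extends to $\CG$ through one factor. Applying (b) to the twist of $\rho$, and then (c), gives \eqref{eq. bound} with $D=0$.

Consider the Galois case, and let $\vartheta$ be the involution of $\CG$ with fixed group $\CR$. Up to powers of $\varsigma$, the restriction of $\Xi$ to $\CR$ is the square of the $\Xi$-function of $\CR$. This gives the first half of \eqref{eq. bound} for large $D$.

By the polar decomposition (\cite{bo} in the $p$-adic case), we can write $g=r_0ak_0$. Here $r_0\in\CR$, the element $k_0$ lies in a fixed compact set, and $a$ lies in one of finitely many split tori on which $\vartheta$ acts by inversion. Since $\vartheta(g)^{-1}g=\vartheta(k_0)^{-1}a^2k_0$, we have $\varsigma(a)\ll\varsigma(g)$, and hence $\varsigma(r_0)\ll\varsigma(g)$. Restricting the integral to a fixed neighbourhood of the identity translated by $r_0^{-1}$, we see that the right side of the second inequality in \eqref{eq. bound} is $\gg\Xi(a)$. It therefore suffices to show that
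$$|\ell'(\rho(a)u)|\ll\Xi(a),\qquad u=\rho(k_0)u_0.$$

We may assume that $a$ lies in one of finitely many closed chambers. There is then a parabolic subgroup $P$, opposite to $\vartheta(P)$, such that $\Ad(a^{-1})$ is bounded on $\Lie(P)$ throughout the chamber. The multiplication map $\CR\times P\to\CG$ is a submersion. Choose $\alpha\in C_c^\infty(\CR)$ with $\ell'\circ\rho(\alpha)=\ell'$.

If $v$ is finite, all the vectors $\rho(a)u$ are fixed by one compact open subgroup of $P$. Let $\beta$ be its probability Haar measure. Then $\alpha*\beta\in C_c^\infty(\CG)$. So $\ell'(\rho(a)u)=\ell'(\rho(\alpha*\beta)\rho(a)u)$ is a smooth matrix coefficient, and (c) applies.

If $v$ is archimedean, fix a large integer $l$. A parametrix for a power of a Laplacian on $P$ expresses the Dirac measure as $\beta_1*Y+\beta_2$, with $\beta_i\in C_c^l(P)$ and $Y$ in the enveloping algebra of $\Lie(P)$. Hence
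$$\ell'(\rho(a)u)=\ell'\left(\rho(\alpha*\beta_1)\rho(a)\rho(\Ad(a^{-1})Y)u\right)+\ell'\left(\rho(\alpha*\beta_2)\rho(a)u\right).$$
The functions $\alpha*\beta_i$ lie in $C_c^l(\CG)$. For $l$ large, the forms $\ell'\circ\rho(\alpha*\beta_i)$ are thus given by vectors with the Sobolev regularity required in (c). The elements $\Ad(a^{-1})Y$ stay bounded, so (c) applies again.
\end{proof}

We say that a cuspidal representation of $G(\BA)$ or $G(\BA_E)$ is \emph{admissible for $E/F$} if
\begin{itemize}
\item it is tempered and has multiplicity one in the cuspidal spectrum, and
\item at some place lying over a split place $v_0$, the local component is supercuspidal or the local group is compact.
\end{itemize}
We fix global lattices, and thereby units of the spherical Hecke algebras at almost all places.

\begin{prop}\label{prop. nonvanishing}
We have the following statements.
\begin{enumerate}
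\item Let $\pi$ be admissible for $E/F$, with $\CP$ and $\CP^\eta$ nonzero on $\pi$, and put $\tau=\pi^\spl$. There are arbitrarily large finite sets $S$ and simple functions $f$, equal to the unit outside $S$, with $I_\tau(f)\neq0$ and the following property. At each non-split $v\in S$, the function $f_v$ has regular support, and the isometry classes of $\FV^{s_g\sigma}$ and $\FV^{gs_g\sigma}$ are constant on that support.
\item Let $\Pi$ be admissible for $E/F$, with $\CP_E$ and $\CP'$ nonzero on $\Pi$, and put $\tau=\Pi^\spl$. Then the same holds for $J_\tau$, with the isometry class of $\FV^{\sigma_\gamma}$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $S$ containing $v_0$, the archimedean places and a non-split place, and so large that both periods are nonzero on vectors of $\pi$ spherical outside $S$. By Lemma \ref{lem. rigidity}, only finitely many $\pi'$ with $\pi'^\spl\cong\tau$ are spherical outside $S$, and they are all tempered.

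By multiplicity one we can enlarge $S$ so that each of these $\pi'$, other than $\pi$, differs from $\pi$ at a place of $S$. This may add new representations $\pi'$. Each of them is non-spherical at an added place, so it also differs from $\pi$ in $S$.

By the density theorem for Hecke algebras, there is a function $f_S$ which kills all $\pi'\neq\pi$ in this finite set and has $I_\pi(f_S\otimes{\bf1}^S)\neq0$. So $I_\tau$ is nonzero on a factorizable function which is the unit outside $S$. In the supercuspidal case we may replace $f_{v_0}$ by the sum of matrix coefficients that has the same action on $\pi_{v_0}$.

Let $v\in S$ be non-split, and fix all components other than $f_v$. By (a), the period $\CP$ on each $\pi'$ factors as $\ell\otimes\ell^v$. Thus $f_v\mapsto I_{\pi'}(f)$ has the form considered in Lemma \ref{lem. integrable}, with $\ell'(u)=\CP^\eta(u\otimes u^v)$ for a fixed smooth vector $u^v$. It follows that $f_v\mapsto I_\tau(f)$ is given by a nonzero locally integrable function.

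The non-regular elements have measure zero. So we may take $f_v$ supported in an arbitrarily small neighbourhood of a regular element. The isometry classes in question are locally constant. Treating the non-split places of $S$ one after another proves (1).

The proof of (2) is the same. Any $\Pi'$ that contributes to $J_\tau$ has a Galois period. It therefore agrees with $\Pi$ at both places above each split place, and Lemma \ref{lem. rigidity} applies.
\end{proof}

\subsection{Base change and distinction}

\begin{thm}\label{thm. main}
Let $E/F$ be a quadratic extension of number fields, and let $n\geq3$.
\begin{enumerate}
\item Let $W\subset V$ be quadratic spaces over $F$ of dimensions $n$ and $n+1$. Let $\pi$ be a cuspidal representation of $G(\BA)$ which is admissible for $E/F$. Suppose that $\CP$ and $\CP^\eta$ are nonzero on $\pi$. Then there are $F$-forms $V'$ of $V_E$ and $W'$ of $W_E$, and a cuspidal base change $\Pi$ of $\pi$ to $G(\BA_E)$, such that $\CP_E$ and $\CP'$ are nonzero on $\Pi$.
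\item Let $\FW\subset\FV$ be quadratic spaces over $E$ of dimensions $n$ and $n+1$, with $F$-forms $W'$ and $V'$. Let $\Pi$ be a cuspidal representation of $\SO(\FV)(\BA_E)\times\SO(\FW)(\BA_E)$ which is admissible for $E/F$. Suppose that $\CP_E$ and $\CP'$ are nonzero on $\Pi$. Then there are $F$-forms $W\subset V$ of $\FW\subset\FV$, and a cuspidal representation $\pi$ of $G(\BA)$ with base change $\Pi$, such that $\CP$ and $\CP^\eta$ are nonzero on $\pi$.
\end{enumerate}
In both cases the discriminants of $V'$ and $W'$ are $\delta^m$ times those of $V$ and $W$. Both $\pi$ and $\Pi$ are tempered, and the Arthur parameter of $\Pi$ is the base change of that of $\pi$.
\end{thm}

\begin{proof}
(1) Let $\FV=V\otimes E$ with its natural conjugation $\sigma$, and let $e$ span $W^\perp$. Take $S$ and $f$ as in Proposition \ref{prop. nonvanishing}(1). We may assume that every $v\notin S$ is odd and unramified in $E$, that $q(e)$ is a unit at $v$, and that the fixed lattice is self-dual at $v$ and contains $e$.

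By Proposition \ref{prop. comparison}(1), there is a regular $g_0\in\SO(V)(F)$ with $\Orb(g_0,f_v)\neq0$ at all non-split places. Put
$$\sigma_1=s_{g_0}\sigma,\qquad\sigma_2=g_0s_{g_0}\sigma.$$
By Lemma \ref{lem. eigenspace} this is a datum. We now construct $f'$ place by place.
\begin{itemize}
\item Let $v\in S$ be non-split. On the support of $f_v$ the two isometry classes are those attached to $g_0$. So every element of the support has a match, and Lemma \ref{lem. regular transfer} gives $f'_v$ with regular support.
\item Let $v\notin S$ be non-split. Theorem \ref{thm. FL}(1), applied to $g_0$, gives a lattice $\Lambda_1$ over $E_v$. By Theorem \ref{thm. FL}(2), a multiple of ${\bf1}_{K_1}$ matches $f_v$. For almost all $v$ we can take $\Lambda_1=\Lambda_0$, and the multiple is one.
\item Let $v$ be split. Write $f_v$ as a finite sum of functions $f_{1,v}*f_{2,v}^\sharp$, and keep one term for which $I_\tau$ is nonzero. Put $f'_v=f_{1,v}\otimes f_{2,v}$. At finite places, and in particular at a supercuspidal place $v_0$, we take $f_{1,v}=f_v$ and an idempotent $f_{2,v}^\sharp$. At almost all places both factors are units.
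\end{itemize}
Then $f'$ is simple, and Proposition \ref{prop. comparison}(2) gives $J_\tau(f')=I_\tau(f)\neq0$. So there is a cuspidal $\Pi$ with $\Pi^\spl\cong\pi^\spl$ on which both periods are nonzero. It is a base change of $\pi$ by Lemma \ref{lem. split}(2).

(2) Let $\sigma_2$ and $\sigma_1$ be the conjugations of $\FV$ and $\FW$ with fixed spaces $V'$ and $W'$. Since $\det\FV=\det\FW\otimes\FW^\perp$, there is a unique extension of $\sigma_1$ to a conjugation of $\FV$ with $\det(\sigma_2\sigma_1)=1$. Let $e$ be a nonzero vector of $\FW^\perp$ fixed by it.

Take $S$ and $f'$ as in Proposition \ref{prop. nonvanishing}(2), with $S$ so large that the fixed lattice can serve as $\Lambda_1$ at every non-split $v\notin S$. Proposition \ref{prop. comparison}(1) gives a regular $\gamma_0$ with nonzero orbital integrals at all non-split places. Put $\sigma=\sigma_{\gamma_0}$. This completes the datum, and defines $W\subset V$.

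At non-split $v\in S$, Lemma \ref{lem. regular transfer} gives a function $f_v$ with regular support matching $f'_v$. At non-split $v\notin S$, Theorem \ref{thm. FL} gives first a lattice $\Lambda_0$ and then a matching function, which is the unit for almost all $v$. At split places put $f_v=f_{1,v}*f_{2,v}^\sharp$. Then $f$ is simple and $I_\tau(f)=J_\tau(f')\neq0$. This gives the required $\pi$.

The statement about discriminants follows from \eqref{eq. datum}. The last sentence of the theorem is Lemma \ref{lem. rigidity}.
\end{proof}

\begin{rem}
If $V$ is definite at a real place that splits in $E$, the local condition holds automatically, and no supercuspidal component is needed. The hypothesis of multiplicity one is used only in Proposition \ref{prop. nonvanishing}. It can fail only through the even orthogonal factor.
\end{rem}

\end{document}
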